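# Conformal blocks for Higgs bundles: factorization over the moduli of stable curves and toric degenerations of Hitchin's moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tsuchiya–Ueno–Yamada theorem for Higgs bundles, for every simple simply connected group and every positive level. The graded pieces of the quantization of the Higgs stack are vector bundles on $\overline{\mathcal M}_{g,n}$, they factorize along the boundary, and their Chern characters form a cohomological field theory. This confirms a prediction of Andersen, Gukov and Pei. For $SL_2$ we deduce that Hitchin's moduli space degenerates, for each trivalent graph, to a pinched cut of a hypertoric variety and then to an explicit toric variety. This realizes the equivariant Verlinde formula as a lattice-point count.

## 1. Introduction

Let $G$ be a simple, simply connected complex group of rank $r$. Fix $T\subset B\subset G$, with Weyl group $W$ and highest root $\theta$. Fix a level $k\ge1$. Let $\Lambda_k$ be the set of dominant weights $\lambda$ with $\langle\lambda,\theta^\vee\rangle\le k$, and put $\lambda^*=-w_0\lambda$.

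### Previous results

For $G$-bundles, the Verlinde formula rests on geometric theorems. The spaces of sections form vector bundles on $\overline{\mathcal M}_{g,n}$ that factorize at the boundary [TUY, BF]. Their Chern characters form a cohomological field theory [MOPPZ]. For $SL_2$ their ranks count lattice points [JW], and the section ring has toric degenerations [Ma].

For Higgs bundles, the corresponding results have been numerical. The equivariant Verlinde formula was proposed by Gukov and Pei [GP]. It was proved by Andersen, Gukov and Pei [AGP] and by Halpern-Leistner, with a vanishing theorem of Teleman [HL]. Residue formulas in ranks two and three were obtained recently [Tr]. Degenerations of Higgs moduli to nodal curves exist for vector bundles [BBN], but to my knowledge no factorization theorem for sections was known.

Andersen, Gukov and Pei showed that the graded dimensions satisfy gluing rules. They predicted [AGP, §1] that these rules come from bundles on $\overline{\mathcal M}_{g,n}$ that factorize and define a cohomological field theory. Motivated by [GP] and [JW], Brown [Br] gave a weighted lattice-point description of the quantization of hypertoric varieties and their cuts.

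### New results

For a stable pointed curve $(C,p_1,\dots,p_n)$, let $\mathcal B(C)$ be the stack of $G$-bundles $E$ with Borel reductions at the $p_i$. Weights $\vec\lambda\in\Lambda_k^n$ define the usual line bundle $L=\Theta^k\otimes\bigotimes L_{\lambda_i}$. Let $\mathcal H(C)$ be the stack of such bundles together with a field
$$\phi\in H^0\big(C,\operatorname{ad}E\otimes\omega_C(\textstyle\sum p_i)\big)$$
whose residues at the $p_i$ lie in the nilradicals of the Borel subalgebras.

A section of $L$ has *degree* $d$ if it is homogeneous of degree $d$ in $\phi$. Spaces of sections always mean direct sums over $d$. Let $\pi:\mathcal H\to\overline{\mathcal M}_{g,n}$ be the universal Higgs stack, and write
$$\mathbb V_{g,\vec\lambda}=\bigoplus_{d\ge0}\mathbb V^d_{g,\vec\lambda}=\pi_*L .$$

A *jet section* is a section on $\mathcal H(C)$ pulled back from the vector bundle over $\mathcal B(C)$ of finite-order jets of $\operatorname{ad}E\otimes\omega_C$ at finitely many smooth unmarked points.

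**Theorem A.** *Each $\mathbb V^d_{g,\vec\lambda}$ is a vector bundle on $\overline{\mathcal M}_{g,n}$. Restriction identifies its fibre at any stable curve $C$ with the space of jet sections of degree $d$ on $\mathcal H(C)$. If $C$ is smooth, every section is a jet section.*

For $\nu\in\Lambda_k$, let $W_\nu\subset W$ be generated by the simple reflections fixing $\nu$, together with $s_\theta$ if $\langle\nu,\theta^\vee\rangle=k$. Put $Z_\nu=\mathbb C[\mathfrak t]^{W_\nu}$, and let $\zeta_\nu(t)$ be its Hilbert series.

Let $\xi:\overline{\mathcal M}'\to\overline{\mathcal M}_{g,n}$ be a gluing map, so that $\overline{\mathcal M}'$ is $\overline{\mathcal M}_{g-1,n+2}$ or $\overline{\mathcal M}_{g_1,n_1+1}\times\overline{\mathcal M}_{g_2,n_2+1}$. Let $\mathbb V'_\nu$ be the bundle $\mathbb V$ on $\overline{\mathcal M}'$ with weights $\nu,\nu^*$ at the two new points. In the second case this is an external tensor product.

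**Theorem B (factorization).** *The bundle $\xi^*\mathbb V_{g,\vec\lambda}$ has a canonical finite filtration by graded subbundles, with associated graded $\bigoplus_{\nu\in\Lambda_k}\mathbb U_\nu$. Here $\mathbb U_\nu$ is a graded $Z_\nu$-module, locally isomorphic to $Z_\nu\otimes\mathbb V'_\nu$, and $\mathbb U_\nu\otimes_{Z_\nu}\mathbb C=\mathbb V'_\nu$ canonically. Hence $\operatorname{ch}_t\mathbb V=\sum_d t^d\operatorname{ch}\mathbb V^d$ satisfies*
$$\xi^*\operatorname{ch}_t\mathbb V_{g,\vec\lambda}=\sum_{\nu\in\Lambda_k}\zeta_\nu(t)\operatorname{ch}_t\mathbb V'_\nu .$$

So these classes form a cohomological field theory over $\mathbb Q[[t]]$, with pairing $\delta_{\lambda\mu^*}/\zeta_\lambda$. We do not impose a unit axiom.

Now let $G=SL_2$, $g\ge2$ and $n=0$. Let $\Gamma$ be a connected trivalent graph of genus $g$, and let $C_\Gamma$ be the corresponding stable curve. Let $\mathbb L_\Gamma$ be the lattice of integer edge labellings $x=(x_e)$ with even sum at each vertex, loops counted twice. A vertex with edges $a,b,c$ gives four linear forms in $(k,x)$:
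$$k-\tfrac12(x_a+x_b+x_c),\quad \tfrac12(-x_a+x_b+x_c),\quad \tfrac12(x_a-x_b+x_c),\quad \tfrac12(x_a+x_b-x_c).\tag{1}$$
Call all of these forms $\ell_i$, and put $\ell_i^-=\max(0,-\ell_i)$.

Introduce a variable $m_e$ of degree one for each edge, and put $h_i=\ell_i(0,m)$. Define
$$p_{k,x}=\tau^k\mathbf e^x\prod_i h_i^{\ell_i^-(k,x)}\ \in\ \mathbb C[m][\tau][\mathbb L_\Gamma].$$
The ring $\bigoplus_{k\ge0,\,x}\mathbb C[m]\,p_{k,x}$ is the homogeneous coordinate ring of the hypertoric variety of the arrangement $\{\ell_i(1,x)=0\}$. The $p_{k,x}$ are its minimal monomials [Br, §6.1]. Put $\epsilon_e=2$ if $x_e\in\{0,k\}$ and $\epsilon_e=1$ otherwise, and set
$$R_\Gamma=\bigoplus_{k\ge0}\ \bigoplus_{x\in\mathbb L_\Gamma,\ 0\le x_e\le k}\mathbb C[m_e^{\epsilon_e}:e]\;p_{k,x}.$$
Thus $\operatorname{Proj}R_\Gamma$ is the cut of the hypertoric variety by the unit cube, pinched along the faces of the cube.

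Order the edges, and let $e(i)$ be the largest edge occurring in $h_i$. Put $s_e=\sum_{e(i)=e}\ell_i^-$ and
$$\Sigma_\Gamma=\{(k,x,y): k\in\mathbb N,\ x\in\mathbb L_\Gamma,\ 0\le x_e\le k,\ y_e\in s_e(k,x)+\epsilon_e\mathbb N\}.$$

We say that an algebra *degenerates* to another if the second is obtained from the first by repeatedly taking associated graded algebras. Each step is a flat family over $\mathbb A^1$, by the Rees construction.

**Theorem C.** *Let $\mathcal R_0$ be the sheaf of functions on the relative Hitchin base $H^0(C,\omega_C^2)$. For $k\ge1$, let $\mathcal R_k$ be $\mathbb V_g$ at level $k$.*

1. *$\mathcal R=\bigoplus\mathcal R_k$ is a flat sheaf of bigraded algebras on $\overline{\mathcal M}_g$. For smooth $C$, $\operatorname{Proj}\mathcal R|_C$ is the moduli space $M_H(C)$ of semistable $SL_2$-Higgs bundles.*
2. *The fibre of $\mathcal R$ at $C_\Gamma$ is a finitely generated domain, and it degenerates to $R_\Gamma$.*
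3. *$R_\Gamma$ degenerates to the affine semigroup algebra $\mathbb C[\Sigma_\Gamma]$.*

*These degenerations preserve both gradings.*

The toric limit is not normal. Its polyhedron is $\{0\le x_e\le1,\ y_e\ge s_e(1,x)\}\subset\mathbb R^{6g-6}$, and the face $y=0$ is the Jeffrey–Weitsman polytope.

### Method

The map $\pi$ is not proper, and the bundles $\mathbb V^d$ need not be projectively flat (§6). So neither proper base change nor the usual connection argument is available.

The main step is that on a smooth curve all sections are jet sections, even with parahoric residues (Proposition 3.4). Jet sections extend in families, which bounds their number on a nodal curve from above. A horospherical degeneration at each node gives the matching lower bound.

Deducing global vanishing from Lie algebra cohomology is an idea of Teleman and his collaborators [FGT, FT, HL]. Horospherical degenerations were applied to ordinary conformal blocks by Manon [Ma].

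## 2. Conventions and quoted results

Let $I\subset G[[z]]$ be the Iwahori subgroup, with Lie algebra $\mathfrak i$ and pronilpotent radical $\mathfrak i^+$. For $\lambda\in\Lambda_k$, let $\hat\lambda$ be the corresponding affine weight of level $k$, and let $H_\lambda$ be the integrable highest weight module.

Let $P_\lambda\supset I$ be the parahoric subgroup given by the simple affine roots orthogonal to $\hat\lambda$. Write $\mathfrak p_\lambda$ for its Lie algebra and $\mathfrak p_\lambda^+$ for the pronilpotent radical. The Levi quotient $\mathfrak m_\lambda$ has Weyl group $W_\lambda$.

The line bundle $\Theta$ is obtained by descent from affine Grassmannians, also in families of stable curves [BF]. We trivialize it along the trivial bundle. By this construction, $\Theta$ on a nodal curve is the pullback of $\Theta$ from any partial normalization. The bundle $L_\lambda$ is associated with the $B$-module $\mathbb C_{-\lambda}$.

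All our stacks of bundles are smooth. They have quasi-compact open substacks whose complements have arbitrarily large codimension: bound the instability on the normalization. In each cohomological degree we may therefore treat them as quasi-compact when computing the cohomology of vector bundles and their direct limits.

We use the following results.

**(F1)** [Te1] Let $C$ be smooth and let $\mathbf x\subset C$ be finite and non-empty. On the moduli of bundles with formal trivializations at $\mathbf x$, the bundle $\Theta^k$ has no higher cohomology. Its space of sections is $\bigoplus_{\vec\mu}N_{\vec\mu}\otimes\bigotimes_{x\in\mathbf x}H_{\mu_x}$. Here $N_{\vec\mu}$ is the space of conformal blocks, that is, of sections of $L$ on $\mathcal B(C,\mathbf x)$ with weights $\vec\mu$.

**(F2)** [Sl, Theorem 2.3] For $\lambda,\mu\in\Lambda_k$,
$$H^{>0}\big(I,\ H_\mu\otimes\mathbb C_{-\hat\lambda}\otimes\mathbb C[\mathfrak i^+]\big)=0.$$
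To obtain this form, decompose by loop rotation, with $\delta$ the basic imaginary root. Slofstra's theorem covers the dominant weights $\hat\lambda+j\delta$ that are weights of $H_\mu$. The others are not $\le\hat\mu$, so their cochain complexes vanish.

**(F3)** [TW, Lemma 1.5, Theorem 2.15] Let $C$ be smooth of genus $g\ge0$. For representations $U_j$ of $G$, the total direct image of $\Theta^k\otimes\boxtimes_jE(U_j)$ from $C^d\times\mathrm{Bun}_G$ to $C^d$ is coherent. Moreover, there are $\vartheta_f\in\mathbb C[[t]]^\times$ and $u_\lambda(f)\in\mathbb C[[t]]$, independent of $g$ and $n$, such that
$$\chi_g(\vec\lambda):=\sum_dt^d\chi\big(\mathcal B(C),L\otimes\operatorname{Sym}^dT_{\mathcal B}\big)=\sum_f\vartheta_f^{1-g}\prod_iu_{\lambda_i}(f).\tag{2}$$
Here $T_{\mathcal B}$ is the tangent complex, and $f$ runs over a set of cardinality $|\Lambda_k|$. This case of the Teleman–Woodward index formula is written out in [AGP].

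**(F4)** [TUY], [BF, Theorem 1.7] In a family of stable pointed curves, the direct image of $L$ from $\mathcal B$ is a vector bundle and commutes with base change.

**(F5)** [Te2], [TW, §1] Consider a locally closed point of a smooth stack. Suppose its stabilizer is $T\ltimes\exp\mathfrak u$, with $\mathfrak u$ nilpotent, and its normal space is $N$. The local cohomology of a perfect complex $F$ along this point is computed by a spectral sequence from
$$\big(\textstyle\bigwedge\mathfrak u^*\otimes\operatorname{Sym}N\otimes\det N\otimes H^*(F|_{\rm pt})\big)^T .$$

## 3. Smooth curves

In this section $C$ is smooth and connected, with weighted marked points. We do not assume stability. Give each marked point, of weight $\lambda$, one of two types:

| type | group | lattice | Higgs fields |
|---|---|---|---|
| nilpotent | $I$ | $\mathfrak i$ | $\mathfrak i^+\,dz/z$ |
| free | $P_\lambda$ | $\mathfrak p_\lambda^+$ | $\mathfrak p_\lambda\,dz/z$ |

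Let $\mathcal B$ be the stack of parahoric bundles with these local groups. The bundle $L$ descends to $\mathcal B$, because it is trivial on each $P_\lambda/I$. Let $\mathcal E$ be the vector bundle on $C\times\mathcal B$ that extends the adjoint bundle across the marked points by the given lattices. Put
$$\mathbf R=\bigoplus_d\mathbf R_d,\qquad \mathbf R_d=R\Gamma\big(\mathcal B,\ L\otimes\operatorname{Sym}^d(R\Gamma(C,\mathcal E)[1])\big).$$
By Serre duality, $\mathbf R$ is the cohomology of $L$ on the derived stack of Higgs bundles of the given types. At a free point, invariant polynomials of the residue in $\mathfrak m_\lambda$ make $\mathbf R$ a $Z_\lambda$-module.

**Lemma 3.1.** *Replacing a free point by a point with group $I$ and Higgs fields in $\mathfrak i\,dz/z$ replaces $\mathbf R$ by $\mathbf R\otimes_{Z_\lambda}\mathbb C[\mathfrak t]$. Replacing it by a nilpotent point gives $\mathbf R\otimes^L_{Z_\lambda}\mathbb C$.*

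*Proof.* The first operation is derived base change, under the residue map, along the Grothendieck resolution $\widetilde{\mathfrak m}_\lambda\to\mathfrak m_\lambda$. The derived direct image of the structure sheaf under this resolution is $\mathcal O_{\mathfrak m_\lambda}\otimes_{Z_\lambda}\mathbb C[\mathfrak t]$. The nilpotent type is the derived fibre over $0\in\mathfrak t$. ∎

For $x\in C$, let $P_x$ be the local group, and let $Q_x$ be the quotient of $\mathfrak g((z))$ by the local lattice. We also write $Q_x$ for the associated bundle $\mathcal E(\infty x)/\mathcal E$ on $\mathcal B$. At an unmarked point, $P_x=G[[z]]$ and $\lambda_x=0$. There, multiplication by $z$ identifies $Q_x$ with the module of a free point of weight $0$.

**Lemma 3.2.** *For all $x$, $\mu$ and $m$, the $P_x$-module $H_\mu\otimes\mathbb C_{-\hat\lambda_x}\otimes\operatorname{Sym}^mQ_x$ has no higher cohomology.*

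*Proof.* At a nilpotent point this is (F2). At a free point, $\operatorname{Sym}Q_x=\mathbb C[\mathfrak p_\lambda]$. The $I$-module $\mathbb C[\mathfrak i]$ has a filtration, finite in each degree, with associated graded $\mathbb C[\mathfrak t]\otimes\mathbb C[\mathfrak i^+]$. So (F2) also holds with $\mathbb C[\mathfrak i]$ in place of $\mathbb C[\mathfrak i^+]$. The derived induction of $\mathbb C[\mathfrak i]$ to $P_\lambda$ is $\mathbb C[\mathfrak p_\lambda]\otimes_{Z_\lambda}\mathbb C[\mathfrak t]$, which has $\mathbb C[\mathfrak p_\lambda]$ as a direct summand. ∎

**Lemma 3.3 (the cylinder).** *Let $C=\mathbb P^1$, with $0$ free of weight $\lambda$ and $\infty$ nilpotent of weight $\mu^*$. Then $\mathbf R_d=0$ for $d>0$. The complex $\mathbf R_0$ is $\mathbb C$ if $\lambda=\mu$, and zero otherwise.*

*Proof.* We have $\mathcal B=I^-\backslash G((z))/P_\lambda$, where $I^-\subset G[z^{-1}]$ is the opposite Iwahori subgroup. Its points are indexed by the affine Weyl translates $w\hat\lambda$. Define finite sets of positive affine roots
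$$\Phi=\{\beta>0:(\beta,w\hat\lambda)<0\}\ \subset\ \Psi=\{\beta>0:(\beta,w\hat\lambda)\le0\}.$$

At the point $w$, automorphisms and deformations are the kernel and cokernel of $w\mathfrak p_\lambda\oplus\mathfrak i^-\to\mathfrak g((z))$. Replacing $\mathfrak p_\lambda$ by $\mathfrak p^+_\lambda$ gives $H^*(\mathcal E)$. The weights are therefore:

- $\Psi$ on $\mathfrak u^*$ and on $H^1(\mathcal E)$;
- $\Phi$ on $N$;
- $-\Phi$ on $H^0(\mathcal E)$;
- $\hat\mu-w\hat\lambda$ on $L$.

Apply (F5) with $H^*(F|_{\rm pt})=L\otimes\operatorname{Sym}H^1(\mathcal E)\otimes\bigwedge H^0(\mathcal E)$. The factor $\det N$ absorbs the weights of $\bigwedge H^0(\mathcal E)$. So every weight has the form $\hat\mu-w\hat\lambda+\gamma$, with $\gamma\in\mathbb N\Psi$.

Such a weight is trivial on $T$ only if $w\hat\lambda=\hat\mu+\gamma+j\delta$ for some $j$. In that case
$$(\gamma,\gamma)=(\gamma,w\hat\lambda)-(\gamma,\hat\mu)\le0 .$$
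The form is positive semidefinite on the affine root lattice, so $\gamma\in\mathbb N\delta$. Since $(\gamma,w\hat\lambda)\le0$ and $(\delta,w\hat\lambda)=k>0$, we get $\gamma=0$.

Then $w\hat\lambda$ is dominant, so $w$ is the open point and $\lambda=\mu$. At the open point, $\gamma=0$ leaves only the constants. ∎

**Proposition 3.4.**

1. *$H^i(\mathbf R)=0$ for $i>0$.*
2. *If all marked points are free, then $H^0(\mathbf R)$ is spanned by the images of the spaces $H^0(\mathcal B,L\otimes\operatorname{Sym}\bigoplus_{x\in\mathbf x}Q_x)$, where $\mathbf x$ runs over finite sets of unmarked points.*

*Proof.* **Step 1: a complex on the symmetric power.** Let $F_d$ be the derived direct image of $L\otimes\mathcal E^{\boxtimes d}$ from $C^d\times\mathcal B$ to $C^d$. It is a bounded coherent complex. To see this, pull back to Iwahori level, which does not change $F_d$. There $\mathcal E\subset\operatorname{ad}E$, and the quotient is supported at the marked points and filtered by weight line bundles. Bott's theorem reduces the claim to (F3).

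Let $K_d$ be the sign-isotypic part of the direct image of $F_d$ on the smooth projective variety $C^{(d)}=C^d/S_d$. The Künneth formula gives
$$\mathbf R_d=R\Gamma(C^{(d)},K_d)[d].$$

Let $D=\sum d_x\,x$ be a closed point of $C^{(d)}$. The local cohomology of $\mathcal E$ along $x$ is $Q_x[-1]$, so the Künneth formula with supports gives
$$R\Gamma_D(K_d)[d]=R\Gamma\Big(\mathcal B,\ L\otimes\bigotimes_x\operatorname{Sym}^{d_x}Q_x\Big).\tag{3}$$
Present $\mathcal B$ as the quotient by $\prod P_x$ of the moduli of bundles trivialized at the marked points and at the support of $D$. By (F1) and Lemma 3.2, the complex (3) is concentrated in cohomological degree zero, where it equals
$$\bigoplus_{\vec\mu}N_{\vec\mu}\otimes\bigotimes_xA^{d_x}_{x,\mu_x},\qquad A^m_{x,\mu}=\big(H_\mu\otimes\mathbb C_{-\hat\lambda_x}\otimes\operatorname{Sym}^mQ_x\big)^{P_x}.\tag{4}$$

Put $M_d=R\mathcal Hom(K_d,\omega_{C^{(d)}})$. By local duality, the completed stalk of $\mathcal H^j(M_d)$ at $D$ is dual to $H^{d-j}_D(K_d)$. Hence $M_d$ is a coherent sheaf. By Serre duality,
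$$H^i(\mathbf R_d)^*=H^{-i}(C^{(d)},M_d).\tag{5}$$
This proves assertion 1.

**Step 2: there is no torsion at a free point.** Let $p$ be a free point, and let $\Delta_p\subset C^{(d)}$ be the divisor of those $D$ that contain $p$. We claim that a local equation of $\Delta_p$ acts injectively on $M_d$.

Suppose $p$ has multiplicity $m\ge1$ in $D$. In the completed local ring at $D$, an equation of $\Delta_p$ is $e_m=z_1\cdots z_m$, the product of the coordinates of the $m$ points near $p$. In (4) it acts only on the factor $A^m_{p,\mu_p}$. By local duality, it suffices to prove:

$(*_m)$ *For all $\lambda_p,\mu\in\Lambda_k$, the operator $e_m$ is surjective on $A^m_{p,\mu}$.*

This statement does not involve the curve. We prove it by induction on $m$, using the cylinder of Lemma 3.3 with $p=0$ and $d=m$.

By $(*_{m'})$ for $m'<m$, the subsheaf of $M_m$ annihilated by the ideal of $\Delta_0$ is supported at the single point $m\cdot0$. But $H^0(M_m)=0$ by (5) and Lemma 3.3. So this subsheaf is zero, and $e_m$ is surjective on (4) for $D=m\cdot0$. That module has $A^m_{0,\mu}$ as a direct summand, because $N_{\mu,\mu^*}\neq0$ and $A^0_{\infty,\mu^*}=\mathbb C$. This proves $(*_m)$, and with it the claim.

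**Step 3: generation.** By (5), a linear form on $H^0(\mathbf R_d)$ is a global section of $M_d$. The form kills the image of (3) exactly when the germ of the section at $D$ is zero. Suppose this holds for every $D$ that avoids the marked points. Then the section is supported on $\bigcup_p\Delta_p$, so it vanishes by Step 2. This proves assertion 2. ∎

The cylinder also gives a short proof of the numerical gluing rules of [AGP].

**Corollary 3.5.**
$$\chi_g(\vec\lambda)=\sum_\nu\zeta_\nu\,\chi_{g-1}(\vec\lambda,\nu,\nu^*),\qquad \chi_{g_1+g_2}(\vec\lambda,\vec\mu)=\sum_\nu\zeta_\nu\,\chi_{g_1}(\vec\lambda,\nu)\,\chi_{g_2}(\vec\mu,\nu^*).$$

*Proof.* Lemmas 3.1 and 3.3 give $\chi_0(\lambda,\mu^*)=\delta_{\lambda\mu}/\zeta_\lambda$. By (2), this says
$$\sum_f\vartheta_fu_\lambda(f)u_{\mu^*}(f)=\delta_{\lambda\mu}/\zeta_\lambda .$$
The matrix $(u_\lambda(f))$ is square, so $\sum_\nu\zeta_\nu u_\nu(f)u_{\nu^*}(f')=\delta_{ff'}/\vartheta_f$. Substitute this in (2). ∎

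## 4. Nodal curves

### 4.1. Flatness

Let $C$ be a stable curve with $N$ marked points, possibly disconnected. Let $\widetilde{\mathcal H}(C)$ be defined like $\mathcal H(C)$, but with residues anywhere in the Borel subalgebras. The Cartan parts of the residues give a map $m:\widetilde{\mathcal H}(C)\to\mathfrak t^N$.

**Lemma 4.1.** *Every fibre of $m$ has dimension at most $2b$, where $b=\dim\mathcal B(C)$.*

This is the expected dimension. So the natural local equations of the fibres form regular sequences. Consequently the derived and classical Higgs stacks agree. For a family over a smooth base $S$, the map $\widetilde{\mathcal H}\to S\times\mathfrak t^N$ is flat, with local complete intersection fibres.

*Proof.* First let $C$ be smooth; we may assume it is connected. The nilpotent cone in $\mathcal H(C)=T^*\mathcal B$ has dimension at most $b$, by Ginzburg's argument [Gi], which works in any genus as follows.

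A nilpotent $\phi$ takes values in the nilradical of some $B$-reduction $E_B$ over $C$. Consider the stack of parabolic bundles with a $B$-reduction in fixed relative positions to the marked flags. It is smooth, and $\phi$ annihilates the image of its tangent space $H^1(C,\mathcal E\cap\operatorname{ad}E_B)$. So the nilpotent cone is covered by countably many conormal sets of maps to $\mathcal B$. These sets are isotropic.

Let $d_j$ be the degrees of the basic invariants. The Hitchin base $\bigoplus_jH^0\big(\omega_C^{d_j}((d_j-1)\sum p_i)\big)$ has dimension $b$, by Riemann–Roch and stability. Scaling $\phi$ to zero and using semicontinuity, all Hitchin fibres have dimension at most $b$. Hence $\dim m^{-1}(0)\le2b$. The same scaling argument bounds all fibres of $m$.

Now induct on the number of nodes. Let $C'$ be the normalization of one node, with both branches marked. Then $b=b'+r$. Fix the Cartan residues at the old marked points, and consider two stacks:

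- the corresponding fibre $Y$ of $\widetilde{\mathcal H}(C)$;
- the locus $Y'\subset\widetilde{\mathcal H}(C')$ where, in addition, the new Cartan residues satisfy $m^-=-w_0m^+$.

By induction, $\dim Y'\le2b'+r$. Both stacks map to the stack of Higgs bundles on $C'$ with no flags, and arbitrary residues $a^\pm$, at the two branches. A non-empty fibre of $Y$ has dimension $\dim Z_G(a^+)$. The fibre of $Y'$ over the same point has dimension $\dim Z_G(a^+)-r$, by the dimension formula for Springer fibres. Hence $\dim Y\le\dim Y'+r\le2b$. ∎

### 4.2. Opened curves

An *opened curve* $X$ consists of:

- a stable pointed curve $C$, possibly disconnected, with weights in $\Lambda_k$;
- a set $\Pi$ of disjoint pairs $(q^+,q^-)$ of marked points, each with weights of the form $(\nu,\nu^*)$.

Define $\mathcal H(X)\subset\widetilde{\mathcal H}(C)$ by $m^-=-w_0m^+$ at each pair and $m=0$ at the other marked points. It is flat over $\mathfrak t^\Pi$.

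For a finite set $\mathbf x$ of smooth unmarked points, put
$$J_{\mathbf x}(X)=H^0\Big(\mathcal B(C),\ L\otimes\operatorname{Sym}\bigoplus_{x\in\mathbf x}Q_x\Big).$$
Since $Q_x$ is dual to the jets of $\phi$ at $x$, this space maps to $H^0(\mathcal H(X),L)$. Let $V(X)$ be the union of the images, that is, the space of jet sections.

Define $\chi_X(t)=\sum\chi_X^dt^d$ as the product of the $\zeta_\nu$ over the pairs and of the series (2) over the connected components of $C$, using arithmetic genera.

**Proposition 4.2.** *If $C$ is smooth, then $V(X)$ has Hilbert series $\chi_X$. It is stable under multiplication by $Z_\nu$ for each pair. If also $\Pi=\emptyset$, then $V(X)=H^0(\mathcal H(X),L)$.*

*Proof.* Let $\mathbf W$ be the complex $\mathbf R$ with all points free, tensored over the components of $C$. It is a module over $Z=\bigotimes Z_{\lambda_i}$. By Proposition 3.4, it has no cohomology in positive degrees.

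By Lemmas 3.1 and 4.1, both $\mathbf W\otimes_Z\mathbb C[\mathfrak t^N]$ and $\mathbf W\otimes_Z^L\mathbb C$ compute cohomology on classical stacks. So they have no cohomology in negative degrees. Since $\mathbb C[\mathfrak t^N]$ is free over $Z$, it follows that $\mathbf W$ is an ordinary graded module and $\operatorname{Tor}_1^Z(\mathbf W,\mathbb C)=0$. Hence $\mathbf W$ is free over $Z$, and the Hilbert series of $\mathbf W\otimes_Z\mathbb C$ is the product of the series (2).

Base change now gives $H^0(\mathcal H(X),L)=\mathbf W\otimes_Z\mathbb C[\mathfrak t^\Pi]$. The spaces $J_{\mathbf x}$ are the same at parahoric and Iwahori level. By Proposition 3.4(2), $V(X)$ is therefore the image of $\mathbf W$. The image of $Z$ in $\mathbb C[\mathfrak t^\Pi]$ is $\bigotimes_\Pi Z_\nu$, so by freeness
$$V(X)=\mathbf W\otimes_Z\bigotimes_\Pi Z_\nu .\tag{6}$$
All the assertions follow. ∎

### 4.3. Opening a node

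Fix a node of $X$. Let $X_\nu$ be the opened curve obtained by normalizing this node and adding its branches $(q^+,q^-)$ to $\Pi$, with weights $(\nu,\nu^*)$. By Corollary 3.5,
$$\chi_X=\sum_{\nu\in\Lambda_k}\chi_{X_\nu}.\tag{7}$$
Let $\gamma=2\rho^\vee$ be the sum of the positive coroots, and write $|\nu|=\langle\nu,\gamma\rangle$.

**Lemma 4.3.** *The space $V(X)$ has a finite increasing filtration $F_j$ by graded subspaces, with surjective symbol maps*
$$F_j/F_{j-1}\longrightarrow\bigoplus_{\nu\in\Lambda_k,\ |\nu|=j}V(X_\nu).$$
*The filtration and the symbol maps are compatible with multiplication of sections.*

*Proof.* Let $\mathcal F$ be the stack of parabolic bundles on the partial normalization, with frames at $q^\pm$. The stack of bundles for $X$ is $\mathcal F/G_{\rm diag}$, and that for $X_\nu$ is $\mathcal F/(B\times B^-)$.

Let $U_\nu$ be the irreducible representation of highest weight $\nu$, with highest weight vector $v_\nu$. Let $J_\nu$ be the multiplicity space of $U_\nu\otimes U_\nu^*$ in the $G\times G$-module $H^0(\mathcal F,L\otimes\operatorname{Sym}\bigoplus Q_x)$. Then
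$$J_{\mathbf x}(X)=\bigoplus_\nu J_\nu\otimes\mathrm{id}_{U_\nu},\qquad J_{\mathbf x}(X_\nu)=J_\nu\otimes v_\nu\otimes v_\nu^*.\tag{8}$$

We have $J_\nu=0$ unless $\nu\in\Lambda_k$. Indeed, the simple affine root at $q^+$ defines a $\mathbb P^1$-fibration. On its fibres the $Q_x$ are trivial, and the line bundle has degree $k-\langle\nu,\theta^\vee\rangle$.

Let $F_j$ be the image of the summands of (8) with $|\nu|\le j$. For $f=\sum_{|\nu|\le j}f_\nu\otimes\mathrm{id}$, put
$$\tilde f(s)=s^j\,(\gamma(s)^{-1},1)\cdot f .$$
This is polynomial in $s$, and $\tilde f(0)=\sum_{|\nu|=j}f_\nu\otimes v_\nu\otimes v_\nu^*$. We take $\tilde f(0)$ as the symbol. This construction is multiplicative, and it is surjective by (8). It remains to show that it is well defined on $V(X)$.

Consider framed Higgs bundles with residues $a^\pm\in\mathfrak g$ at $q^\pm$, subject to the conditions of $X$ at the other marked points. In the product of this stack with $\mathbb A^1_s$, define $\mathcal Z$ by the following equations on root components, where $\alpha=0$ denotes the Cartan component:
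$$s^{\langle\alpha,\gamma\rangle}a^+_\alpha+a^-_\alpha=0\quad(\alpha\ge0),\qquad a^+_\alpha+s^{-\langle\alpha,\gamma\rangle}a^-_\alpha=0\quad(\alpha<0).$$
Its fibres are as follows.

- $\mathcal Z_1$ is a $G$-torsor over $\mathcal H(X)$.
- For $s\neq0$, $\mathcal Z_s=(\gamma(s)^{-1},1)\mathcal Z_1$.
- $\mathcal Z_0$ is given by $a^+\in\mathfrak b$, $a^-\in\mathfrak b^-$ and $a_0^++a_0^-=0$. It is a $B\times B^-$-torsor over $\mathcal H(X_\nu)$.

By Lemma 4.1, $\mathcal Z_0$ has the expected dimension, so $s$ is not a zero divisor on $\mathcal Z$. If $f$ vanishes on $\mathcal H(X)$, then $\tilde f$ vanishes on $\mathcal Z$ for $s\neq0$, hence on all of $\mathcal Z$. So $\tilde f(0)$ vanishes on $\mathcal Z_0$. Its summands have distinct $T\times T$-weights, so they vanish separately. ∎

### 4.4. Families

**Proposition 4.4.** *For every opened curve, $\dim V^d(X)=\chi^d_X$, and the symbol maps of Lemma 4.3 are isomorphisms.*

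*Consider a family of opened curves over a smooth variety $S$. Let $\mathcal V^d$ be the sheaf of degree $d$ sections of $L$ whose restrictions lie in $V^d(X_s)$ for all closed points $s$ of some dense open set. Then $\mathcal V^d$ is a vector bundle, and restriction identifies its fibre at every $s$ with $V^d(X_s)$.*

*Proof.* **Lower bound.** Proposition 4.2, Lemma 4.3 and (7) give $\dim V^d(X)\ge\chi_X^d$, by induction on the number of nodes.

**Jet sections extend.** Take $s\in S$ and a finite set $\mathbf x$ of smooth unmarked points of $X_s$. After étale localization, we may assume that $S$ is affine and that $\mathbf x$ extends to disjoint sections with formal coordinates.

Let $\mathbf H_S$ be the space of sections of $L$ on the relative stack of parabolic bundles with formal trivializations along $\mathbf x$. Define $\mathbf H_s$ in the same way for the fibre. Regluing at $\mathbf x$ makes both into smooth integrable modules of level $k$. So both are direct sums of modules $\bigotimes H_{\mu_x}$ [DLM].

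Their highest weight vectors are the sections of $L$ with additional flags and weights $\vec\mu$ at $\mathbf x$. By (F4), the restriction $\mathbf H_S\to\mathbf H_s$ is surjective on highest weight vectors. It is therefore a split surjection of modules. Tensoring with $\operatorname{Sym}\bigoplus Q_x$ and taking $G[[z]]^{\mathbf x}$-invariants shows that every element of $J_{\mathbf x}(X_s)$ extends over $S$.

**Upper bound.** Let $f_1,\dots,f_l\in V^d(X_s)$ be linearly independent, and extend them as jet sections over $S$. By Krull's intersection theorem, they remain independent on some finite scheme $Y_s\to\mathcal H(X_s)$. We may take $Y_s$ to be a disjoint union of subschemes of charts, each cut out by a system of parameters.

The family of Higgs stacks is flat with Cohen–Macaulay fibres. After étale localization, lifting the parameters therefore gives a finite flat $S$-scheme $Y$ that maps to the family and has fibre $Y_s$. Near $s$, the $f_i$ span a rank $l$ subbundle of the vector bundle $H^0(Y,L)$. So they remain independent on nearby fibres.

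Apply this to a versal deformation, whose general fibre is smooth. Proposition 4.2 gives $l\le\chi_X^d$. This proves the dimension formula. By (7), the symbol maps are then isomorphisms.

**Local freeness.** Now take the $f_i$ to be a basis of $V^d(X_s)$. By the dimension formula, they restrict to a basis of $V^d$ on all nearby fibres.

Let $f$ be a section of $\mathcal V^d$. Then $f|_Y$ lies in the subbundle spanned by the $f_i$ over a dense open set, and hence everywhere. Write $f|_Y=\sum a_if_i|_Y$, with $a_i\in\mathcal O_S$. On a general fibre, $f-\sum a_if_i$ lies in $V^d$ and vanishes on $Y$, so it is zero. By generic freeness it vanishes over a dense open subset of $S$, and by flatness it vanishes everywhere. Thus the $f_i$ form a basis of $\mathcal V^d$. ∎

### 4.5. Proofs of Theorems A and B

Take $S$ étale over $\overline{\mathcal M}_{g,n}$, with $\Pi=\emptyset$. By Proposition 4.2, every section on a smooth fibre is a jet section. So $\mathcal V^d=\mathbb V^d$, and Proposition 4.4 proves Theorem A.

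For Theorem B, work over $\overline{\mathcal M}'$. The bundle $\xi^*\mathbb V$ maps to the bundle $\mathcal V$ of the glued family $X$. This map is an isomorphism on fibres, hence an isomorphism. Define $\mathbb U_\nu$ to be the bundle $\mathcal V$ of the family $X_\nu$.

The decomposition (8) holds in families, and each summand surjects onto its counterpart on a fibre. In each degree, the spaces $F_j$ have constant dimension by Proposition 4.4. They therefore form subbundles. The symbol maps are $\mathcal O$-linear on jets and well defined on every fibre. So they give an isomorphism $\operatorname{gr}\xi^*\mathbb V\cong\bigoplus_\nu\mathbb U_\nu$.

Membership of $\mathbb U_\nu$ can be tested on smooth fibres, so $\mathbb U_\nu$ is a $Z_\nu$-module by Proposition 4.2. Restriction to $m^+=0$ maps $\mathbb U_\nu$ onto $\mathbb V'_\nu$, since both are generated by the same jets. Over an affine chart, choose a graded splitting of this surjection. It induces a map
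$$Z_\nu\otimes\mathbb V'_\nu\to\mathbb U_\nu .$$

This map is injective on each fibre. Indeed, $\mathcal H(X_\nu)$ is flat over $\mathfrak t$, so sections that are linearly independent at $m^+=0$ are linearly independent over $\mathbb C[\mathfrak t]$. The two sides have equal ranks in each degree, so the map is an isomorphism.

Finally, filter $\mathbb U_\nu$ by the powers of the augmentation ideal of $Z_\nu$. This gives $\operatorname{ch}_t\mathbb U_\nu=\zeta_\nu\operatorname{ch}_t\mathbb V'_\nu$. ∎

## 5. Toric degenerations for $SL_2$

For $G=SL_2$, the Cartan residue at a marked point is the eigenvalue of the residue on the flag line. The condition at a pair is $m^-=m^+$.

**Lemma 5.1.** *Let $C$ be $\mathbb P^1$ with three marked points of weights $0\le x_a,x_b,x_c\le k$. If their sum is odd, then $H^0(\widetilde{\mathcal H}(C),L)=0$. If it is even, then*
$$H^0(\widetilde{\mathcal H}(C),L)=\mathbb C[m_a,m_b,m_c]\cdot\prod_{i=0}^3\sigma_i^{\ell_i}\,h_i^{\ell_i^-}.$$
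*Here the $\ell_i$ are the four forms (1), and the $\sigma_i$ are the canonical sections of four divisors $D_i\subset\mathcal B(C)$.*

*Proof.* If the sum is odd, the centre acts on $L$ by $-1$, so there are no sections. Suppose it is even.

The stack $\mathcal B(C)$ has an open point with stabilizer $\pm1$: the trivial bundle with three distinct flags. Every other point is $\mathcal O(j)\oplus\mathcal O(-j)$, with $j\ge0$ and each flag in one of the two summands. Put $\eta_e=1$ if the flag at $e$ lies in $\mathcal O(j)$, and $\eta_e=-1$ otherwise. Let $n_+$ be the number of plus signs. If $j=0$, we may assume $n_+\ge2$.

At such a point, let $\mathbb G_m$ act on the two summands with weights $1$ and $-1$. Then:

- the normal space $N=H^1(\mathcal O(-2j-n_+))$ has weight $-2$ and dimension $\kappa=2j+n_+-1$;
- the algebra $\mathfrak u=H^0(\mathcal O(2j+n_+-3))$ has weight $2$ and dimension $\kappa-1$;
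- the fibre of $L$ has weight $-(2kj+\sum\eta_ex_e)$.

There are four points $D_i$ with $\kappa=1$, and $L$ has weight $-2\ell_i$ at $D_i$. Since $L$ is trivial at the open point, $L=\mathcal O(\sum\ell_iD_i)$.

We first show that the points with $\kappa\ge2$ can be discarded. At these points the weight of $L$ is at most $0$, because $0\le x_e\le k$. The stack $\widetilde{\mathcal H}$ corresponds to the bundle $\mathcal E$ with lattices $\mathfrak i^+$. For this bundle $H^0(\mathcal E)=\mathfrak u$, and $H^1(\mathcal E)$ has weights $0$ and $-2$. Every weight in (F5) is therefore at most $-2\kappa+2(\kappa-1)<0$, and the local cohomology vanishes.

Over the remaining five points, $H^0(\mathcal E)=0$, so the Higgs fields form a vector bundle $\mathcal G$ of rank three. The residue map $m:\mathcal G\to\mathcal O^3$ is an isomorphism at the open point. At $D_i$, the fibre of $\mathcal G$ is the sum of $N^*$ and the two-dimensional space of diagonal fields. By the residue theorem, its image under $m$ is the plane $h_i=0$.

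The bundle $(\det\mathcal G)^{-1}$ has weight $-2$ at $D_i$, so $\det m$ vanishes there to order exactly one. Near $D_i$ we therefore have fibre coordinates $(m',m'',w)$, where $(m',m'',h_i)$ is a basis of the linear forms in $m$, and $h_i=\sigma_iw$.

Over the open point, a section has the form $f(m)\prod\sigma_i^{\ell_i}$ for a polynomial $f$. In these coordinates, it is regular along $D_i$ exactly when $h_i^{\ell_i^-}$ divides $f$. ∎

*Proof of Theorem C.* (1) By Theorem A, $\mathcal R$ is a direct sum of vector bundles, so it is flat. On fibres, its product is multiplication of sections. For smooth $C$ we have $H^0(\mathcal H(C),\Theta^k)=H^0(M_H,\Theta^k)$ [HL]; for $g\ge3$ this is also Hartogs' theorem. The Hitchin map is projective and $\Theta$ is relatively ample, so the Proj of the fibre is $M_H$.

(2) Open the nodes of $C_\Gamma$ one at a time. By Lemma 4.3 and Proposition 4.4, each step passes to an associated graded algebra. At level $k\ge1$ the result is $\bigoplus_xV(X_{k,x})$. Here $X_{k,x}$ is the disjoint union of the three-pointed lines, with one pair of weight $x_e\in[0,k]$ for each edge.

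By Lemma 5.1, only $x\in\mathbb L_\Gamma$ contribute. For such $x$, the free graded module $\mathbf W$ in (6) has rank one. Its generator is the product, over the vertices, of the generators in Lemma 5.1. Writing $\tau^k\mathbf e^x$ for $\prod\sigma_i^{\ell_i(k,x)}$, this product is $p_{k,x}$. Since $Z_{x_e}=\mathbb C[m_e^{\epsilon_e}]$, formula (6) gives the corresponding summand of $R_\Gamma$.

At level zero, a linear form on $H^0(C_\Gamma,\omega^2)$ is a combination of evaluations at smooth points. Applied to $\det\phi$, it gives a jet section of filtration degree zero. The biresidues at the nodes are coordinates on $H^0(C_\Gamma,\omega^2)$, and their symbols are $-m_e^2$. So level zero contributes $\mathbb C[m_e^2:e]$.

The iterated associated graded algebra is therefore $R_\Gamma$. It is a domain, and it is finitely generated by part (3). Both properties pass to the fibre of $\mathcal R$, since the filtrations are finite in each bidegree.

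(3) Take leading monomials in the $m_e$ for the lexicographic order. This amounts to filtering successively by the degree in each $m_e$. The leading monomial of $h_i$ is $m_{e(i)}$. So the leading monomials of $R_\Gamma$ are exactly the $\tau^k\mathbf e^xm^y$ with $(k,x,y)\in\Sigma_\Gamma$.

The functions $s_e$ are convex and piecewise linear. Hence the lattice points satisfying $0\le x_e\le k$ and $y_e\ge s_e(k,x)$ form a finitely generated semigroup $\overline\Sigma$. We have $2\overline\Sigma\subset\Sigma_\Gamma\subset\overline\Sigma$. So $\mathbb C[\Sigma_\Gamma]$ is a submodule of a finite $\mathbb C[2\overline\Sigma]$-module, and it is finitely generated. ∎

**Corollary 5.2.** *The degree $d$ part of $H^0(M_H,\Theta^k)$ has dimension $\#\{(k,x,y)\in\Sigma_\Gamma:\sum y_e=d\}$. For $k,d\ge1$, the algebraic cut $\operatorname{Proj}\bigoplus_jH^0(M_H,\Theta^{jk})^{\le jd}$ is connected by flat families to a projective toric variety with polytope*
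$$\Big\{0\le x_e\le1,\quad y_e\ge s_e(1,x),\quad \sum y_e\le d/k\Big\}.$$

*Proof.* All the families in Theorem C preserve both gradings. ∎

Equivalently, the Hilbert series at level $k$ is
$$\sum_{x\in\mathbb L_\Gamma,\ 0\le x_e\le k}\frac{t^{\sum_i\ell_i^-(k,x)}}{\prod_e(1-t^{\epsilon_e})}.$$
Numerically this is the state sum of [GP]. Its exponent is the slack function of [Br], and Theorem C explains why. For $g=k=2$, both trivalent graphs give $(10+12t+10t^2)/(1-t^2)^3$.

## 6. Failure of projective flatness

Andersen, Gukov and Pei also suggested a projectively flat connection on these bundles. No such connection preserving the grading exists in general.

**Proposition 6.1.** *For $G=SL_2$, $k\ge2$ and $g$ large, the bundle $\mathbb V^1_g$ on $\mathcal M_g$ is not projectively flat.*

*Proof.* Let $F$ be the non-zero bundle of conformal blocks on $\mathcal M_{g,1}$ with the adjoint weight, and let $\varpi:\mathcal M_{g,1}\to\mathcal M_g$ be the projection. On each curve, $F$ is the complex $F_1$ of Proposition 3.4. So $\varpi_*F=0$, and pairing with the Higgs field gives an isomorphism $R^1\varpi_*F\cong\mathbb V^1_g$.

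By [MOPPZ], $\operatorname{ch}F=\operatorname{rk}F\cdot e^{\alpha+u\psi}$, where $\alpha$ is pulled back from $\mathcal M_g$ and $u\in\mathbb Q$. Grothendieck–Riemann–Roch gives
$$\operatorname{ch}\mathbb V^1_g=-\operatorname{rk}F\cdot e^\alpha\sum_{j\ge0}\frac{B_{j+1}(u)}{(j+1)!}\,\kappa_j ,$$
where the $B_j$ are the Bernoulli polynomials.

A projectively flat bundle satisfies $\operatorname{ch}_1^2=2\operatorname{ch}_0\operatorname{ch}_2$. This would make $B_2(u)^2\kappa_1^2$ a multiple of $\kappa_2$. But $B_2(u)=u^2-u+\frac16$ has no rational root, and $\kappa_1^2$ and $\kappa_2$ are linearly independent for large $g$ [Mi]. ∎

For general $G$, Theorem A gives flat families of section rings over $\overline{\mathcal M}_{g,n}$. We have not proved that their fibres at nodal curves are finitely generated, except in the case of Theorem C.

## References

- [AGP] J. E. Andersen, S. Gukov, D. Pei, *The Verlinde formula for Higgs bundles*, arXiv:1608.01761.
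- [BBN] V. Balaji, P. Barik, D. S. Nagaraj, *A degeneration of moduli of Hitchin pairs*, IMRN (2016).
- [BF] P. Belkale, N. Fakhruddin, *Triviality properties of principal bundles on singular curves*, Algebr. Geom. 6 (2019).
- [Br] B. C. W. Brown, *Equivariant quantisation of hypertoric varieties via symplectic cuts*, arXiv:2611.14090.
- [DLM] C. Dong, H. Li, G. Mason, *Regularity of rational vertex operator algebras*, Adv. Math. 132 (1997).
- [FGT] S. Fishel, I. Grojnowski, C. Teleman, *The strong Macdonald conjecture and Hodge theory on the loop Grassmannian*, Ann. of Math. 168 (2008).
- [FT] E. Frenkel, C. Teleman, *Geometric Langlands correspondence near opers*, arXiv:1306.0876.
- [Gi] V. Ginzburg, *The global nilpotent variety is Lagrangian*, Duke Math. J. 109 (2001).
- [GP] S. Gukov, D. Pei, *Equivariant Verlinde formula from fivebranes and vortices*, Comm. Math. Phys. 355 (2017).
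- [HL] D. Halpern-Leistner, *The equivariant Verlinde formula on the moduli of Higgs bundles*, with an appendix by C. Teleman, arXiv:1608.01754.
- [JW] L. Jeffrey, J. Weitsman, *Bohr–Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula*, Comm. Math. Phys. 150 (1992).
- [Ma] C. Manon, *The algebra of conformal blocks*, J. Eur. Math. Soc. 20 (2018).
- [Mi] E. Miller, *The homology of the mapping class group*, J. Differential Geom. 24 (1986).
- [MOPPZ] A. Marian, D. Oprea, R. Pandharipande, A. Pixton, D. Zvonkine, *The Chern character of the Verlinde bundle over $\overline{\mathcal M}_{g,n}$*, J. Reine Angew. Math. 732 (2017).
- [Sl] W. Slofstra, *A Brylinski filtration for affine Kac–Moody algebras*, Adv. Math. 229 (2012).
- [Te1] C. Teleman, *Borel–Weil–Bott theory on the moduli stack of $G$-bundles over a curve*, Invent. Math. 134 (1998).
- [Te2] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).
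- [Tr] O. Trapeznikova, *Residue formulas for equivariant Euler characteristics on parabolic $SL_2$- and $SL_3$-Higgs moduli spaces*, arXiv:2611.39075.
- [TUY] A. Tsuchiya, K. Ueno, Y. Yamada, *Conformal field theory on universal family of stable curves with gauge symmetries*, Adv. Stud. Pure Math. 19 (1989).
- [TW] C. Teleman, C. Woodward, *The index formula for the moduli of $G$-bundles on a curve*, Ann. of Math. 170 (2009).
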